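\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\bd}{\mathsf{b}}
\DeclareMathOperator{\im}{img}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{sdt}{$L^2$ Serre Duality Theorem}
\newtheorem*{main}{Main Theorem}

\begin{document}
\title[Serre duality on Lipschitz domains]{Serre Duality in Sobolev Spaces on Lipschitz Domains and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre duality is established in the Sobolev spaces of every real order on pseudoconvex domains with Lipschitz boundary, and on annuli between them, provided there is a strictly plurisubharmonic function near the boundary. On a Lipschitz pseudoconvex domain in a Stein manifold, one linear operator is shown to solve the $\overline{\partial}$-equation in all Sobolev spaces at once. This answers questions of Shaw and of Straube. An application is given to $\overline{\partial}$-closed extension of forms. An example shows that no modulus of continuity weaker than the Lipschitz one will do.
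\end{abstract}
\maketitle

\section{Introduction}
Serre duality pairs the Dolbeault cohomology of a complex manifold with its cohomology with compact supports, whenever the operator $\dbar$ has closed range. Chakrabarti and Shaw \cite[Theorem~2]{CS1} gave it the following Hilbert space form. Here $E$ is a Hermitian holomorphic vector bundle on an $n$-dimensional Hermitian manifold $\Omega$, and the subscript $c$ refers to the minimal realization of $\dbar$.

\begin{sdt}
The Hodge star induces an isomorphism of Hilbert spaces from $H^{p,q}_{L^2}(\Omega,E)$ onto $H^{n-p,n-q}_{c,L^2}(\Omega,E^*)$ if and only if $\dbar$ has closed range in $L^2_{p,q}(\Omega,E)$ and in $L^2_{p,q+1}(\Omega,E)$.
\end{sdt}

The reach of this theorem, and of its analog in the Sobolev space $W^s$, therefore depends on where closed range can be proved. On a smoothly bounded pseudoconvex domain, Kohn \cite{Ko} proved it for $s\geq0$, using a function which is strictly plurisubharmonic near the boundary. For $s=1$, a boundary of class $\mathcal{C}^{1,1}$ is enough in $\cx^n$ (see \cite{Ha2,CH1}). For general Lipschitz boundaries, positive $s$ could be reached only when $s$ is small (see \cite{BC,Ha1}), and the case $s=1$ is Problem~3 in Shaw's survey \cite{Sh3}. On the annulus between two pseudoconvex domains, closed range in $L^2$ is known when the hole is of class $\mathcal{C}^{1,1}$ (see \cite{Sh1,Sh2,CH1}), and for certain special Lipschitz holes (see \cite{CLS}). For a general Lipschitz hole, the results of \cite[\S4]{CS1} require $s\geq1$. In this paper we remove these restrictions. The notation is explained in \S\ref{sec-notation}.

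\begin{main}
Let $E$ be a holomorphic vector bundle on a complex manifold $X$ of dimension $n\geq2$. Let $D\Subset\Omega_1\Subset X$ be pseudoconvex domains with Lipschitz boundary, and let $\Omega=\Omega_1\setminus\ol D$. We allow $D=\emptyset$, and also $\Omega_1=X$ if $X$ is compact. Suppose that there is a smooth strictly plurisubharmonic function on a neighborhood of $\bd\Omega$. Then for every real $s$ and all $p,q$, the operator $\dbar$ has closed range in $W^s_{p,q}(\Omega,E)$, and integration identifies the dual of $H^{p,q}_{W^s}(\Omega,E)$ with $H^{n-p,n-q}_{c,W^{-s}}(\Omega,E^*)$.
\end{main}

More is true when $X$ is Stein. For a Lipschitz pseudoconvex domain $\Omega\Subset X$ we construct a homotopy formula $f=\dbar Tf+T\dbar f$ in which a single operator $T$ is bounded on $W^s(\Omega)$ for all real $s$ (Theorem~\ref{thm-homotopy}). In particular $H^{p,q}_{W^s}(\Omega)=0$ for $q\geq1$, which solves Shaw's problem. It also follows that $\dbar$ can be solved smoothly up to a Lipschitz boundary; earlier results of this kind assume piecewise smoothness \cite{MS} or a suitable Stein neighborhood basis \cite{Du}.

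The existence of one operator for all $s$ has been a question even for smooth boundaries (see \cite[\S5.2]{Str}). Kohn's operators depend on $s$, and the Bergman projection of a worm domain is not bounded on all $W^s$ \cite{Ba}. Such operators are known on strongly pseudoconvex domains, among others (see \cite{SY,Ya}), and one is announced for smooth domains in $\cx^2$ in the preprint \cite{Eh}. As an application, we extend the theorem of \cite{CS1} on $\dbar$-closed extension of forms from $s\geq1$ to all real $s$, and we compute the cohomology of the annulus (Theorem~\ref{thm-extension}).

None of the hypotheses of the Main Theorem can be omitted. For pseudoconvexity see \cite{LS}, and for the plurisubharmonic function see \cite{CS2}. As for the boundary, we show that for any modulus of continuity weaker than the Lipschitz one, there is a pseudoconvex hole in $\cx^2$ with that regularity for which $L^2$ Serre duality fails on the annulus (Proposition~\ref{prop-example}). We do not settle the problems in \cite{Sh3} on domains in $\cx\mathbb{P}^n$, where a strictly plurisubharmonic function near the boundary is not known to exist.

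The idea of the proof is to place H\"ormander's $L^2$ solution operator between the two convolutions of Rychkov's reproducing formula \cite{Ry}. These convolutions commute with $\dbar$ and never leave the domain, so the boundary is never differentiated. The resulting local operators are patched with the help of Kohn's weights. Rychkov's construction was brought to the $\dbar$-problem by Shi and Yao \cite{SY}, in combination with integral kernels, and summing $L^2$ solutions over a sequence of scales goes back to Dufresnoy \cite{Du}. The passage from the hole to the annulus follows \cite{CS1,LS,FLS,CH2}.

The paper is organized as follows. In \S\ref{sec-notation} we set up the duality and the convolution kernels. In \S\ref{sec-solving} we solve the $\dbar$-equation on pseudoconvex domains. In \S\ref{sec-duality} we prove the Main Theorem, and in \S\ref{sec-extension} we treat the extension of forms. The last section contains the example.

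\section{Notation and preliminaries}\label{sec-notation}
Throughout, $X$ and $E$ are as in the Main Theorem. Domains need not be connected. A domain $\Omega\Subset X$ has \emph{Lipschitz} (resp.\ \emph{continuous}) boundary if, in suitable holomorphic coordinates near each boundary point, it is the region on one side of the graph of a Lipschitz (resp.\ continuous) function. It is \emph{pseudoconvex} if it meets small coordinate balls about its boundary points in pseudoconvex open subsets of $\cx^n$.

\subsection{Sobolev spaces of forms}
For $s\in\rl$, let $W^s_{p,q}(\Omega,E)$ be the Hilbert space of restrictions to $\Omega$ of $E$-valued $(p,q)$-currents of class $W^s$ on $X$, with the quotient norm. Let $\wt W^s_{p,q}(\Omega,E)$ be the space of currents of class $W^s$ on $X$ with support in $\ol\Omega$. We drop $p,q,\Omega,E$ when no confusion can arise, and we put $W^{-\infty}=\bigcup_sW^s$.

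If $\bd\Omega$ is Lipschitz, then $W^s(\Omega)$ is the usual Sobolev space, and there is a linear extension operator $\mathcal{E}$ which is bounded from $W^s(\Omega)$ to $W^s(X)$ for every $s$ (see \cite{Ry}). In particular $\bigcap_sW^s(\Omega)=\mathcal{C}^\infty(\ol\Omega)$.

We consider $\dbar$ as a closed operator on $W^s(\Omega)$, whose domain
\[ A^s=\{f\in W^s(\Omega)\mid \dbar f\in W^s(\Omega)\}\]
carries the graph norm. We write $\dbar_c$ for the closed operator on $\wt W^s(\Omega)$ defined in the same way, with $\dbar$ taken in the sense of currents on $X$. The cohomology groups of these two operators are $H^{p,q}_{W^s}(\Omega,E)$ and $H^{p,q}_{c,W^s}(\Omega,E)$. An operator defined on $W^{-\infty}$ is \emph{regular from $W$ to $A$} if it is bounded from $W^s$ to $A^s$ for every real $s$. Operators regular from $A$ to $A$ are defined likewise.

Since the Dolbeault complex is elliptic, there are a pseudodifferential operator $\mathcal{G}$ of order $-1$ on $X$ and a smoothing operator $\mathcal{S}$ such that, on compactly supported currents,
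\begin{equation}\label{eq-parametrix}
\dbar\mathcal{G}+\mathcal{G}\dbar=I-\mathcal{S}.
\end{equation}

\subsection{The transpose of $\dbar$}
Let $\bd\Omega$ be continuous. The pairing $\langle f,g\rangle=\int_X\tilde f\wedge g$, where $\tilde f$ is any $W^s$ extension of $f$, identifies $\wt W^{-s}_{n-p,n-q}(\Omega,E^*)$ with the dual of $W^s_{p,q}(\Omega,E)$ (see \cite[Theorems~3.14 and 3.29]{Mc}). For $f\in\mathcal{C}^\infty(\ol\Omega)$ of total degree $\deg f$, the definition of $\dbar g$ gives
\begin{equation}\label{eq-parts}
\langle\dbar f,g\rangle=(-1)^{\deg f+1}\langle f,\dbar g\rangle .
\end{equation}
The next lemma is the formal part of the duality. It is proved as in the case $s=0$ treated in \cite{CS1,LS}.

\begin{lemma}\label{lem-duality}
Let $\Omega\Subset X$ have continuous boundary.
\begin{enumerate}
\item Up to sign, $\dbar_c$ acting on $\wt W^{-s}_{n-p,n-q-1}(\Omega,E^*)$ is the transpose of $\dbar$ acting on $W^s_{p,q}(\Omega,E)$. Hence one of them has closed range if and only if the other does, and then $\im\dbar_c$ is the annihilator of $\ker\dbar$.
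\item If $\dbar$ has closed range in $W^s_{p,q}(\Omega,E)$ and in $W^s_{p,q+1}(\Omega,E)$, then the pairing identifies $H^{n-p,n-q}_{c,W^{-s}}(\Omega,E^*)$ with the dual of $H^{p,q}_{W^s}(\Omega,E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $\mathcal{C}^\infty(\ol\Omega)$ is dense in $A^s$. Indeed, after a partition of unity, we may convolve extensions of $f$ and $\dbar f$ with an approximate identity, displaced in the direction of the graph so that only values in $\Omega$ are used. By \eqref{eq-parts}, the functional $f\mapsto\langle\dbar f,g\rangle$ on $A^s$ is therefore bounded in the $W^s$ norm exactly when $\dbar g\in\wt W^{-s}$. This and the closed range theorem give (1).

A functional on $H^{p,q}_{W^s}$ is represented by some $g\in\wt W^{-s}$ which annihilates $\im\dbar$, that is, by some $g\in\ker\dbar_c$. By (1), the functional is zero exactly when $g\in\im\dbar_c$. This gives (2).
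\end{proof}

For $s=0$, part (1) shows that $\dbar_c$ is the minimal realization used in \cite{CS1}.

\subsection{Kernels supported in a cone}
On $\cx^n=\rl^{2n}$ write $\langle\xi\rangle=(1+\abs\xi^2)^{1/2}$. For $t\geq1$ put
\[ \norm{F}_{s,t}=\big\|\langle\xi/t\rangle^s\widehat F\big\|_{L^2},\qquad \phi^t(x)=t^{2n}\phi(tx).\]
Multiplication by a fixed compactly supported smooth function, followed by a fixed change of coordinates, is bounded for $\norm{\cdot}_{s,t}$, uniformly for $t\geq1$ and $s$ in a bounded interval. For integers $s\geq0$ this is the chain rule, and the general case follows by duality and interpolation.

We need a compactly supported variant of the reproducing formula in \cite{Ry}.

\begin{lemma}\label{lem-kernels}
Let $\Gamma\subset\rl^{2n}$ be a nonempty open convex cone, and let $r>0$. There are $\phi_j,\psi_j\in\mathcal{C}^\infty_0(\rl^{2n})$, $j\geq0$, supported in $\{-y\mid y\in\Gamma,\ \abs y<r\}$, such that for all $t\geq1$, $F\in W^s$ and $g_j\in L^2$ we have $\sum_j\psi_j^t*\phi_j^t*F=F$ and
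\begin{equation}\label{eq-lp}
\sum_j4^{js}\norm{\phi_j^t*F}_{L^2}^2\leq C\norm{F}_{s,t}^2,\qquad
\Big\|\sum_j\psi_j^t*g_j\Big\|_{s,t}^2\leq C\sum_j4^{js}\norm{g_j}_{L^2}^2 .
\end{equation}
The constant $C$ is uniform for $t\geq1$ and $s$ in a bounded interval.
\end{lemma}
\begin{proof}
There is a continuous rapidly decreasing function $\mu$ on $[1,\infty)$ with integral $1$, all of whose higher moments vanish (see \cite[Chapter~VI, \S3.2]{Ste}). Take $\eta\in\mathcal{C}^\infty_0(-\Gamma)$ with integral $1$, and put
\[\theta(x)=\int_1^\infty\mu(\lambda)\lambda^{-2n}\eta(x/\lambda)\,d\lambda.\]
Then $\theta$ is a Schwartz function supported in $-\Gamma$, and $\widehat\theta-1$ vanishes to infinite order at $0$.

Let $\zeta\in\mathcal{C}^\infty_0(\{\abs x<r/2\})$ equal $1$ near $0$. For $j\geq0$ let $m_j$ be the Fourier transform of $\zeta(x)2^{2nj}\theta(2^jx)$, and put $m_{-1}=0$. For $j\geq0$, the difference $m_j(\xi)-\widehat\theta(2^{-j}\xi)$ is $O(2^{-jN}\langle\xi\rangle^{-N})$ for every $N$. So with $x_j=2^{-j}\langle\xi\rangle$ we have, for all $j\geq-1$,
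\[ \abs{m_j}\leq C_N\min(1,x_j^{-N}),\qquad\abs{1-m_j}\leq C_Nx_j^N.\]
Define
\[\widehat\phi_j=m_j-m_{j-1},\qquad\widehat\psi_j=3(m_j+m_{j-1})-2(m_j^2+m_jm_{j-1}+m_{j-1}^2).\]
The supports are as stated, since $\Gamma$ is a convex cone. We have $\widehat\psi_j\widehat\phi_j=Q(m_j)-Q(m_{j-1})$ with $Q(m)=3m^2-2m^3$, so $\sum_j\widehat\psi_j\widehat\phi_j$ converges boundedly to $1$.

The polynomials defining $\widehat\phi_j$ and $\widehat\psi_j$ vanish at $(0,0)$ and at $(1,1)$. Hence $|\widehat\phi_j|+|\widehat\psi_j|\leq C_N\min(x_j,x_j^{-1})^N$. Taking $N\geq\abs s+1$, we get
\[\sum_j4^{js}|\widehat\phi_j(\xi)|^2\leq C\langle\xi\rangle^{2s},\qquad\sum_j4^{-js}|\widehat\psi_j(\xi)|^2\leq C\langle\xi\rangle^{-2s}.\]
Replace $\xi$ by $\xi/t$. Then \eqref{eq-lp} follows from Plancherel's theorem and the Cauchy--Schwarz inequality.
\end{proof}

\section{The $\dbar$-problem on Lipschitz pseudoconvex domains}\label{sec-solving}
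In this section $\Omega\Subset X$ is pseudoconvex with Lipschitz boundary, and $\varphi$ is a smooth real function on $X$ which is strictly plurisubharmonic near $\bd\Omega$. We say that we are in the \emph{global case} if $\varphi$ is strictly plurisubharmonic near all of $\ol\Omega$. This can be arranged whenever $X$ is Stein. The index $p$ is fixed, and the \emph{degree} of a $(p,q)$-form means $q$.

\subsection{The basic construction}
Choose finitely many charts, indexed by $\alpha$, on which $E$ is holomorphically trivial and $\varphi$ is strictly plurisubharmonic. In each chart choose relatively compact concentric balls $B_1^\alpha,B_2^\alpha,B_3^\alpha$ of radii $r_\alpha,2r_\alpha,3r_\alpha$, and an open convex cone $\Gamma_\alpha$, so that:
\begin{itemize}
\item the balls $B_1^\alpha$ cover $\bd\Omega$, and in the global case they cover $\ol\Omega$;
\item $V_\alpha=\Omega\cap B_2^\alpha$ is pseudoconvex;
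\item $x+y\in\Omega$ whenever $x\in V_\alpha$, $y\in\Gamma_\alpha$ and $\abs y<r_\alpha$.
\end{itemize}
The last property is where the Lipschitz condition enters. Choose $\chi_\alpha\in\mathcal{C}^\infty_0(B_1^\alpha)$ and $\chi_0\in\mathcal{C}^\infty_0(\Omega)$ with $\chi_0+\sum_\alpha\chi_\alpha=1$ on $\Omega$. In the global case take $\chi_0=0$.

Fix $t\geq1$, and take the kernels of Lemma~\ref{lem-kernels} for $\Gamma_\alpha$ and $r_\alpha$. Acting on coefficients in the chart $\alpha$, define
\[\Phi_j^\alpha f=(\phi_j^t*f)|_{V_\alpha},\qquad\Psi_j^\alpha g=\psi_j^t*g^0,\]
where $f\in W^{-\infty}(\Omega)$, $g\in L^2(V_\alpha)$, and $g^0$ is the extension of $g$ by zero.

For $x\in V_\alpha$ the function $\phi_j^t(x-\cdot)$ has compact support in $\Omega$. So $\Phi_j^\alpha f$ can be computed from any extension of $f$, it is smooth up to the boundary, and $\dbar\Phi_j^\alpha f=\Phi_j^\alpha\dbar f$. For $x\in\Omega\cap B_1^\alpha$ the function $\psi_j^t(x-\cdot)$ has compact support in $V_\alpha$. So if $g$ and $\dbar g$ are in $L^2(V_\alpha)$, then
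\begin{equation}\label{eq-commute}
\dbar\Psi_j^\alpha g=\Psi_j^\alpha\dbar g\quad\text{and}\quad\sum_j\Psi_j^\alpha\Phi_j^\alpha f=f\qquad\text{on }\Omega\cap B_1^\alpha.
\end{equation}

Let $\mathsf H=\bigoplus_\alpha L^2_{p,*}(V_\alpha)$, with the Euclidean norms of the charts. Let $\mathsf H_t$ be the same space with the weight $e^{-t\varphi}$, and let $\mathsf D\subset\mathsf H$ be the domain of $\dbar$ with its graph norm. For a Hilbert space $\mathsf Y$, let $\ell^2_s(\mathsf Y)$ be the space of sequences $(g_j)_{j\geq0}$ in $\mathsf Y$ with $\sum_j4^{js}\norm{g_j}^2<\infty$. Operators on $\mathsf Y$ act on sequences termwise. Put
\[\iota f=(\Phi_j^\alpha f)_{\alpha,j},\qquad
\pi g=\sum_\alpha\chi_\alpha\sum_j\Psi_j^\alpha g_j^\alpha,\qquad
\rho g=\sum_\alpha\dbar\chi_\alpha\wedge\sum_j\Psi_j^\alpha g_j^\alpha .\]
By \eqref{eq-lp}, the maps $\iota:W^s\to\ell^2_s(\mathsf H)$ and $\pi,\rho:\ell^2_s(\mathsf H)\to W^s$ are bounded for every $s$. By \eqref{eq-commute}, on $\Omega$ we have
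\begin{equation}\label{eq-relations}
\pi\iota=1-\chi_0,\qquad\dbar\iota=\iota\dbar,\qquad\dbar\pi=\pi\dbar+\rho,\qquad\dbar\rho=-\rho\dbar,
\end{equation}
the last two on $\ell^2_s(\mathsf D)$. Hence $\iota:A^s\to\ell^2_s(\mathsf D)$ and $\pi,\rho:\ell^2_s(\mathsf D)\to A^s$ are bounded as well.

Let $\Pi$ be the orthogonal projection of $\mathsf H_t$ onto $\ker\dbar$. For $g$ of positive degree, let $Kg$ be the solution of $\dbar u=\Pi g$ of least norm in $\mathsf H_t$, and let $K=0$ in degree $0$. Since each $V_\alpha$ is pseudoconvex, H\"ormander's theorem \cite[Lemma~4.4.1]{Ho} shows that $K$ exists and that
\begin{equation}\label{eq-hormander}
\norm{Kg}_{\mathsf H_t}\leq Ct^{-1/2}\norm g_{\mathsf H_t},
\end{equation}
with $C$ independent of $t$. We have $\dbar K=\Pi$ in positive degrees, and $K\dbar=I-\Pi$ on $\mathsf D$. In particular $K$ and $\Pi$ are bounded from $\mathsf H$ to $\mathsf D$.

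\begin{prop}\label{prop-basic}
Let $G=\pi K\iota$. Let $R=-\rho K\iota$ in positive degrees, and $R=\pi\Pi\iota$ in degree $0$. Then $G$ and $R$ are regular from $W$ to $A$, and on $W^{-\infty}$ we have
\begin{equation}\label{eq-basic}
\dbar G+G\dbar=(1-\chi_0)I-R.
\end{equation}
\end{prop}
\begin{proof}
Regularity follows from the bounds just stated. By \eqref{eq-relations}, we have $G\dbar=\pi K\dbar\iota=\pi(I-\Pi)\iota$ in every degree. In positive degrees $\dbar G=\pi\Pi\iota+\rho K\iota$, and in degree $0$ we have $G=0$. Adding gives \eqref{eq-basic}.
\end{proof}

\subsection{Use of weights}
We now show that the error term $R$ can be made small.

\begin{lemma}\label{lem-small}
For each $k$ there is a $t\geq1$ such that $\sum_m\norm{R^m}_{W^s\to W^s}<\infty$ in every positive degree, for all $\abs s\leq k$.
\end{lemma}
\begin{proof}
Let $M=\iota\rho$. We claim that the norm of $M$ on $\ell^2_s(\mathsf H_t)$ is at most a constant $C_k$, independent of $t\geq1$ and of $\abs s\leq k$.

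First consider the unweighted space $\ell^2_s(\mathsf H)$. The operator $M$ is a finite sum of operators of the following kind: form $\sum_j\psi_j^t*(g_j^\alpha)^0$, multiply by fixed cutoffs, pass to another chart and frame, convolve with the kernels $\phi_i^t$ of that chart, and restrict. So the claim for $\ell^2_s(\mathsf H)$ follows from \eqref{eq-lp} and the uniform invariance of the norms $\norm\cdot_{s,t}$.

To insert the weight, let $e_m$ be multiplication by the characteristic function of $\{m\leq t\varphi<m+1\}$, where $m\in\mathbb{Z}$. All the kernels are supported within distance $O(1/t)$ of the origin, and $t\varphi$ varies by $O(1)$ over such distances. So there is a $c$, independent of $t$, such that $e_mMe_l=0$ when $\abs{m-l}>c$. Using unweighted norms in the two middle terms, we get
\[\norm{Mg}^2_{\ell^2_s(\mathsf H_t)}\leq\sum_me^{-m}\norm{e_mMg}^2\leq C\sum_me^{-m}\sum_{\abs{l-m}\leq c}\norm{e_lg}^2\leq C_k^2\norm g^2_{\ell^2_s(\mathsf H_t)}.\]
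This proves the claim.

By \eqref{eq-hormander} we can now fix $t$ so large that $KM$ has norm at most $\frac12$ on $\ell^2_s(\mathsf H_t)$ for all $\abs s\leq k$. For this fixed $t$, the norms of $\mathsf H$ and $\mathsf H_t$ are equivalent. Since $R^{m+1}=\pm\rho(KM)^mK\iota$, we obtain $\norm{R^{m+1}}=O(2^{-m})$.
\end{proof}

\subsection{Closed-range property}
\begin{theorem}\label{thm-finite}
Let $\Omega\Subset X$ be a pseudoconvex domain with Lipschitz boundary, and suppose that there is a smooth strictly plurisubharmonic function near $\bd\Omega$. Then for every real $s$ and every $q\geq1$, the range of $\dbar$ in $W^s_{p,q}(\Omega,E)$ is closed and $H^{p,q}_{W^s}(\Omega,E)$ is finite dimensional.
\end{theorem}
\begin{proof}
Choose $t$ by Lemma~\ref{lem-small}, with $k\geq\abs s$. Let $\chi_0'\in\mathcal{C}^\infty_0(\Omega)$ equal $1$ near the support of $\chi_0$, and put $G_1=G+\chi_0\mathcal{G}\chi_0'$. By \eqref{eq-parametrix} and \eqref{eq-basic}, we have $\dbar G_1+G_1\dbar=I-R_1$, where
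\[(R_1-R)f=\chi_0\mathcal{S}(\chi_0'f)+\chi_0\mathcal{G}(\dbar\chi_0'\wedge f)-\dbar\chi_0\wedge\mathcal{G}(\chi_0'f).\]
The operator $R_1-R$ gains a derivative, so it is compact on $W^s$.

Let $\mathcal{Z}$ and $\mathcal{B}$ be the kernel and the range of $\dbar$ in $W^s_{p,q}$. For $f\in\mathcal{Z}$ we have $f-R_1f=\dbar G_1f\in\mathcal{B}$. Hence $R_1$ preserves $\mathcal{Z}$, and $(I-R_1^m)\mathcal{Z}\subset\mathcal{B}$ for every $m$. Choose $m$ with $\norm{R^m}<1$. The operator $R_1^m-R^m$ is compact. Composing with the orthogonal projection onto $\mathcal{Z}$, we see that $R_1^m|_{\mathcal{Z}}$ is the sum of an operator on $\mathcal{Z}$ of norm less than $1$ and a compact one. So $I-R_1^m$ is Fredholm on $\mathcal{Z}$. Thus $\mathcal{B}$ contains a closed subspace of finite codimension in $\mathcal{Z}$, and the theorem follows.
\end{proof}

\subsection{One operator for all Sobolev spaces}
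Assume from now on that we are in the global case, so that $\pi\iota=I$. For an integer $k\geq0$ and fixed degrees, let $\mathcal{L}_k$ be the Banach space of operators on $A^{-k}$ which are bounded from $A^s$ to $A^s$ for all integers $\abs s\leq k$. Its norm $\norm\cdot_k$ is the largest of these operator norms.

\begin{lemma}\label{lem-approx}
Let $S\in\mathcal{L}_{k+1}$. There is a sequence of operators, regular from $A$ to $A$, which converges to $S$ in operator norm on $A^s$ for every real $\abs s\leq k$. In particular, an operator which lies in every $\mathcal{L}_k$ is regular from $A$ to $A$.
\end{lemma}
\begin{proof}
Take $t=1$. The operator $\sigma=\iota S\pi$ is bounded on $\ell^2_s(\mathsf D)$ for $s=\pm(k+1)$. So its matrix entries satisfy $\norm{\sigma_{ij}}\leq C2^{-(k+1)\abs{i-j}}$. The part $\sigma^{(m)}$ of this matrix on the diagonal $i-j=m$ therefore has norm at most $C2^{ms-(k+1)\abs m}$ on $\ell^2_s(\mathsf D)$, for every real $s$. Since $S=\pi\sigma\iota$, the partial sums of $\sum_m\pi\sigma^{(m)}\iota$ have the required properties.
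\end{proof}

\begin{theorem}\label{thm-homotopy}
Let $\Omega\Subset X$ be a pseudoconvex domain with Lipschitz boundary, and suppose that there is a smooth strictly plurisubharmonic function near $\ol\Omega$. Then there is a linear operator $T$, which maps $W^s_{p,q}(\Omega,E)$ boundedly to $W^s_{p,q-1}(\Omega,E)$ for every real $s$ and every $q\geq1$, such that
\[ f=\dbar Tf+T\dbar f\qquad\text{for all }f\in W^{-\infty}_{p,q}(\Omega,E),\ q\geq1.\]
Moreover, $P=I-T\dbar$ is a bounded projection of $W^s_{p,0}(\Omega,E)$ onto its holomorphic forms, for every real $s$.
\end{theorem}
\begin{proof}
\emph{Step 1: a bounded range of $s$.} Given $k$, choose $t$ by Lemma~\ref{lem-small}, and put $S_k=G\sum_{m\geq0}R^m$ in positive degrees. Then $S_k\in\mathcal{L}_k$. On closed forms, \eqref{eq-basic} reads $\dbar G=I-R$. So $R$ preserves closed forms, and $\dbar S_kf=f$ for every closed $f\in W^{-k}$ of positive degree.

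\emph{Step 2: a homotopy on the spaces $A^s$.} By descending induction on $q\geq1$, we construct operators $U_q$, regular from $A$ to $A$, such that $\dbar U_q+U_{q+1}\dbar=I$ in degree $q$. We start with $U_{n+1}=0$, and use a Mittag-Leffler argument.

Suppose that $U_{q+1}$ is given, and put $J=I-U_{q+1}\dbar$ in degree $q$. Then $J$ is regular from $A$ to $A$, and its values are closed forms. We define $Y_k\in\mathcal{L}_k$ with $\dbar Y_k=J$, beginning with $Y_1=S_1J$. Given $Y_k$, choose by Lemma~\ref{lem-approx} a regular operator $Q$ with $\norm{Q-Y_k}_{k-1}$ small, and put
\[ Y_{k+1}=Q+S_{k+1}(J-\dbar Q).\]
Then $Y_{k+1}\in\mathcal{L}_{k+1}$. Since $J-\dbar Q$ has closed values, $\dbar Y_{k+1}=J$. Also
\[ Y_{k+1}-Y_k=(I-S_{k+1}\dbar)(Q-Y_k),\]
and $S_{k+1}$ does not depend on $Q$. So we can arrange that $\norm{Y_{k+1}-Y_k}_{k-1}\leq2^{-k}$. For each $m$, the sequence $(Y_k)_{k>m}$ then converges in $\mathcal{L}_m$. The limits agree with each other and define an operator $U_q$ with $\dbar U_q=J$. It is regular by Lemma~\ref{lem-approx}.

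\emph{Step 3: a homotopy on the spaces $W^s$.} Take $G$ and $R$ with $t=1$, and put $T=G+UR$. By Proposition~\ref{prop-basic}, $T$ is regular from $W$ to $A$. By \eqref{eq-basic}, $R$ commutes with $\dbar$. So in positive degrees
\[\dbar T+T\dbar=(I-R)+(\dbar U+U\dbar)R=I.\]
In degree $0$ we get $P=R-U\dbar R$, which is bounded on every $W^s$. Finally $\dbar P=\dbar-\dbar T\dbar=0$, and $Pf=f$ if $f$ is holomorphic.
\end{proof}

\begin{cor}
Let $\Omega$ be a relatively compact pseudoconvex domain with Lipschitz boundary in a Stein manifold, and let $q\geq1$. Then $H^{p,q}_{W^s}(\Omega,E)=0$ for every real $s$. If $f\in\mathcal{C}^\infty_{p,q}(\ol\Omega,E)$ is $\dbar$-closed, then $u=Tf$ is smooth on $\ol\Omega$ and $\dbar u=f$.
\end{cor}

\section{Duality}\label{sec-duality}
\subsection{The $\dbar_c$-problem}
Transposing Theorem~\ref{thm-homotopy} solves the $\dbar$-equation with prescribed support (cf.\ \cite[Theorem~3]{CS1}).

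\begin{prop}\label{prop-cauchy}
Let $\Omega$ be as in Theorem~\ref{thm-homotopy}. There is a linear operator $\wt T$, bounded from $\wt W^s_{p,q}(\Omega,E)$ to $\wt W^s_{p,q-1}(\Omega,E)$ for every real $s$, such that $\dbar\wt Tg=g$ on $X$ in each of the following cases:
\begin{enumerate}
\item $q\leq n-1$ and $\dbar g=0$ on $X$;
\item $q=n$ and $\langle h,g\rangle=0$ for every holomorphic $h\in W^{-s}_{n-p,0}(\Omega,E^*)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $T$ be the operator of Theorem~\ref{thm-homotopy} for $E^*$, and define $\wt T$ by $\langle f,\wt Tg\rangle=(-1)^{\deg f}\langle Tf,g\rangle$. If $f$ is smooth on $\ol\Omega$, so is $Tf$, and \eqref{eq-parts} gives
\[\langle f,\dbar\wt Tg+\wt T\dbar g\rangle=\langle T\dbar f+\dbar Tf,g\rangle.\]
The right side equals $\langle f,g\rangle$ if $q\leq n-1$, and $\langle f-Pf,g\rangle$ if $q=n$.
\end{proof}

\subsection{Duality on annuli}
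Let $\Omega=\Omega_1\setminus\ol D$ be as in the Main Theorem, and let $f\in W^s_{p,q}(\Omega,E)$ be $\dbar$-closed. On $\Omega_1$, the current $\dbar\mathcal{E}f$ is supported in $\ol D$. It therefore defines a $\dbar$-closed element
\[\delta f\in\wt W^{s-1}_{p,q+1}(D,E),\]
and the map $\delta$ is linear and bounded.

\begin{lemma}\label{lem-annulus}
For such an $f$ we have the following.
\begin{enumerate}
\item $f$ has a $\dbar$-closed extension $F\in W^{s-1}(\Omega_1)$ if and only if $\delta f=\dbar_cv$ for some $v\in\wt W^{s-1}(D)$. In that case we may take $F=\mathcal{E}f-v$.
\item If $f=\dbar u$ with $u\in W^s(\Omega)$, then $f$ has such an extension.
\item If $F$ is such an extension and $q\geq1$, then $F=\dbar u+F_1$ with $u,F_1\in W^s(\Omega_1)$. Both $u$ and $F_1$ depend linearly and boundedly on the pair $(f,F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The formula $v=\mathcal{E}f-F$ matches the extensions $F$ with the solutions $v$, which gives (1). For (2), take $F=\dbar\mathcal{E}u$. For (3), let $\chi\in\mathcal{C}^\infty_0(\Omega_1)$ equal $1$ near $\ol D$, and put $u=\mathcal{G}(\chi F)$. By \eqref{eq-parametrix},
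\[ F_1=F-\dbar u=(1-\chi)\mathcal{E}f+\mathcal{G}(\dbar\chi\wedge F)+\mathcal{S}(\chi F),\]
and each term lies in $W^s(\Omega_1)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $q\geq1$, and let $\mathcal{Z}$ and $\mathcal{B}$ be the kernel and the range of $\dbar$ in $W^s_{p,q}(\Omega,E)$. Apply Theorem~\ref{thm-finite} to $D$ and $E^*$, with $1-s$ in place of $s$. By Lemma~\ref{lem-duality}, the operator $\dbar_c$ then has closed range on $\wt W^{s-1}(D,E)$. So
\[\mathcal{Z}_1=\{f\in\mathcal{Z}\mid\delta f\in\im\dbar_c\}\]
is closed. It contains $\mathcal{B}$, by parts (1) and (2) of Lemma~\ref{lem-annulus}.

For $f\in\mathcal{Z}_1$, let $v$ be the solution of $\dbar_cv=\delta f$ of least norm. Lemma~\ref{lem-annulus} then gives a bounded linear map $f\mapsto F_1$ from $\mathcal{Z}_1$ to the closed forms in $W^s_{p,q}(\Omega_1,E)$, with $f-F_1|_\Omega\in\mathcal{B}$. By Theorem~\ref{thm-finite} applied to $\Omega_1$, those $f$ for which $F_1$ is exact in $W^s(\Omega_1)$ form a closed subspace of finite codimension in $\mathcal{Z}_1$. This subspace lies in $\mathcal{B}$, so $\mathcal{B}$ is closed. The duality now follows from Lemma~\ref{lem-duality}.
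\end{proof}

\section{$\dbar$-closed extension of forms}\label{sec-extension}
The following result extends the extension theorem of \cite[\S4]{CS1}, and its corollary on annuli, to all real $s$. For $f$ and $h$ smooth up to the boundary, Stokes' theorem turns \eqref{eq-moment} into the familiar condition $\int_{\bd D}f\wedge h=0$.

\begin{theorem}\label{thm-extension}
Let $D\Subset\Omega_1$ be relatively compact pseudoconvex domains with Lipschitz boundary in a Stein manifold of dimension $n\geq2$. Let $\Omega=\Omega_1\setminus\ol D$ and $s\in\rl$. Denote by $\mathcal{O}^{1-s}$ the space of holomorphic forms in $W^{1-s}_{n-p,0}(D,E^*)$.
\begin{enumerate}
\item For $q\leq n-2$, every $\dbar$-closed $f\in W^s_{p,q}(\Omega,E)$ has a $\dbar$-closed extension $F\in W^{s-1}_{p,q}(\Omega_1,E)$. For $q=n-1$, such an extension exists if and only if
\begin{equation}\label{eq-moment}
\langle h,\delta f\rangle=0\qquad\text{for every }h\in\mathcal{O}^{1-s}.
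\end{equation}
In both cases $F$ is given by a linear operator which does not depend on $s$.
\item $H^{p,q}_{W^s}(\Omega,E)=0$ for $1\leq q\leq n-2$ and for $q=n$.
\item The map $f\mapsto\langle\cdot,\delta f\rangle$ induces an isomorphism of $H^{p,n-1}_{W^s}(\Omega,E)$ onto the dual of $\mathcal{O}^{1-s}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\wt T$ be the operator of Proposition~\ref{prop-cauchy} for $D$. Then $F=\mathcal{E}f-\wt T\delta f$ is the extension required in (1). Condition \eqref{eq-moment} is necessary by Lemmas~\ref{lem-annulus} and \ref{lem-duality}.

Let $T$ be the operator of Theorem~\ref{thm-homotopy} for $\Omega_1$. Suppose that $q\geq1$ and that $f$ has a closed extension in $W^{s-1}(\Omega_1)$; this is automatic for $q=n$. With $u$ and $F_1$ as in Lemma~\ref{lem-annulus}, we have $f=\dbar(u+TF_1)$ on $\Omega$, and $u+TF_1\in W^s$. This proves (2). Together with part (2) of Lemma~\ref{lem-annulus}, it also shows that the map in (3) is well defined and injective on cohomology.

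It remains to prove surjectivity. Every functional on $\mathcal{O}^{1-s}$ is represented by some $g\in\wt W^{s-1}_{p,n}(D,E)$. The form $w=\mathcal{G}g+T\mathcal{S}g$ lies in $W^s(\Omega_1)$ and satisfies $\dbar w=g$. So $f=w|_\Omega$ is closed. Moreover $\delta f-g=\dbar_c(\mathcal{E}f-w)$, and this annihilates $\mathcal{O}^{1-s}$.
\end{proof}

\section{Failure of duality on non-Lipschitz domains}
When the hole is the Hartogs triangle, the ordinary Dolbeault cohomology of the annulus is not Hausdorff (see \cite{LS}). We now show that the $L^2$ cohomology can fail to be Hausdorff for a hole which is arbitrarily close to being Lipschitz.

Let $\omega$ be a positive increasing function on $(0,\infty)$ such that $\omega(r)\to0$ and $\omega(r)/r\to\infty$ as $r\to0$. For instance, if $\omega(r)=r\log(1/r)$ near $0$, the boundary below is H\"older continuous of every exponent less than $1$.

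\begin{prop}\label{prop-example}
Let $\Omega_1=\{(z,w)\in\cx^2\mid\abs z<4,\ \abs w<4\}$. There is a pseudoconvex domain $D\Subset\Omega_1$, whose boundary is locally the graph of a function with modulus of continuity $O(\omega)$, such that:
\begin{enumerate}
\item on $\Omega=\Omega_1\setminus\ol D$, the range of $\dbar$ in $L^2_{0,1}(\Omega)$ is not closed;
\item the range of $\dbar$ in $W^1_{0,1}(D)$ is not closed, where $W^1(D)$ is the space of restrictions defined in \S\ref{sec-notation}.
\end{enumerate}
\end{prop}
\begin{proof}
Write $w=x+iy$, and let $\kappa(z)=\max(\abs z-2,0)^2$. The domain
\[ D_0=\{x+\kappa(z)<0,\ \abs w<1\}\]
is convex and lies in $\{\abs z<3\}$. For $k\geq1$ put
\[\tau_k(z)=\tfrac12\log^+\abs z+8^{-k},\qquad y_k=2^{-k-2},\qquad w_k=-\epsilon_k+iy_k,\]
where $0<\epsilon_k\leq y_k/10$ will be chosen below. The function $\tau_k$ is subharmonic, and $0<\tau_k<\pi/4$ for $\abs z\leq3$. Let
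\[ F_k=\{\abs z\leq3,\ \abs{y-y_k}\leq(x+\epsilon_k)\tan\tau_k(z)\},\qquad D=D_0\setminus\bigcup_kF_k.\]
Thus the slice of $F_k$ over $z$ is a sector with vertex $w_k$ and half-angle $\tau_k(z)$.

The sets $F_k\cap D_0$ accumulate only on $\{w=0\}$, which misses $D_0$. So $D$ is open. Over $\{\abs z<3\}$, the complement of $F_k$ is given by
\[\tau_k(z)+\abs{\arg(w-w_k)-\pi}<\pi,\]
where the argument takes values in $(0,2\pi)$ on the slit plane. The left side is plurisubharmonic, so this complement is pseudoconvex. Hence $D$ is pseudoconvex.

Where $\abs w>\frac14$, the domain $D$ coincides with $D_0$. Where $\abs w<\frac12$ and $\abs z<3$, it is given by $x<\min(-\kappa,\inf_kg_k)$, with
\[ g_k(z,y)=\min\big(0,\,-\epsilon_k+\abs{y-y_k}\cot\tau_k(z)\big).\]
The function $g_k$ takes values in $[-\epsilon_k,0]$, and it has a Lipschitz constant $L_k$ which does not depend on $\epsilon_k$. Choose $\epsilon_k$ so small that $\min(\epsilon_k,L_kr)\leq\omega(r)$ for all $r>0$. Then $\bd D$ has the stated regularity. The annulus $\Omega$ is connected, since any point of $\Omega\cap\ol{D_0}$ can be moved out of $\ol{D_0}$ within $\Omega$ by increasing $x$.

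Let $p_k=w_k-\epsilon_k$. For an integer $N\geq2$ put $b_k(w)=N\epsilon_k^{N-1}(w-p_k)^{-N}$. Let $\Omega_z$ be the slice of $\Omega$ over a point $z$ with $\abs z\leq2$. We claim that if $N=N_k$ is large enough, then
\begin{equation}\label{eq-slice}
e^{-2}\tau_k(z)\leq\int_{\Omega_z}\abs{b_k}^2dA\leq4\tau_k(z).
\end{equation}
In the variable $\zeta=(w-w_k)/\epsilon_k$, the integral equals $N^2\int\abs{\zeta+1}^{-2N}dA(\zeta)$. The slice contains $\{\abs{\arg\zeta}<\tau_k(z),\ 0<\abs\zeta<1/N\}$, which gives the lower bound. The disc $\abs{w-p_k}<2\epsilon_k$ lies in the slice of $D_0$, and it meets no sector except the $k$-th. So $\Omega_z$ is contained in the union of the $k$-th sector and the set $\{\abs{\zeta+1}\geq2\}$. On the sector we have $\abs{\zeta+1}\geq1+\abs\zeta/\sqrt2$, so it contributes at most
\[\frac{4N^2\tau_k(z)}{(2N-1)(2N-2)}\leq3\tau_k(z).\]
The other set contributes $\pi N^24^{1-N}/(N-1)$, which is less than $8^{-k}\leq\tau_k(z)$ for large $N$. This proves \eqref{eq-slice}.

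Fix $\chi\in\mathcal{C}^\infty_0(\{\frac12<\abs z<2\})$ equal to $1$ for $\frac34\leq\abs z\leq\frac32$, and put
\[ u_k(z,w)=\chi(z)z^{-k}b_k(w).\]
This function is smooth on $\ol\Omega$, because $\{\abs z\leq2\}\times\{p_k\}\subset D$. By \eqref{eq-slice},
\[\norm{u_k}^2\geq c\int_{1<\abs z<3/2}\abs z^{-2k}\log\abs z\,dA\geq\frac{c'}{k^2}.\]
On the other hand $\tau_k=8^{-k}$ on the unit disc, so
\[\norm{\dbar u_k}^2\leq C\big(4^k8^{-k}+(2/3)^{2k}\big)\leq2C\,2^{-k}.\]

Suppose that $\dbar$ had closed range in $L^2_{0,1}(\Omega)$. Then there would be holomorphic functions $h_k$ on $\Omega$ with $\norm{u_k-h_k}\leq C\norm{\dbar u_k}$. By Hartogs' theorem, $h_k$ extends holomorphically to $\Omega_1$. The means of $\abs{h_k}^2$ over the circles $\abs z=r$ increase with $r$. So the norm of $h_k$ on $\Omega_1$ is bounded by a constant times its norm on $\{3<\abs z<4\}\cap\Omega_1$, where $u_k=0$. Therefore
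\[\norm{u_k}\leq\norm{u_k-h_k}+\norm{h_k}\leq C\norm{u_k-h_k}\leq C'\norm{\dbar u_k}.\]
This is false for large $k$, which proves (1).

Finally, suppose that $\dbar$ had closed range in $W^1_{0,1}(D)$, and hence in $W^1_{2,1}(D)$. Since $\bd D$ is continuous, Lemma~\ref{lem-duality} would show that $\dbar_c$ has closed range in $\wt W^{-1}_{0,2}(D)$. Consider the proof of the Main Theorem with $s=p=0$ and $q=1$, and with $\mathcal{E}$ the extension by zero. It uses nothing else about $D$, so it would contradict (1). This proves (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} D. E. Barrett, \emph{Behavior of the Bergman projection on the Diederich--Forn{\ae}ss worm}, Acta Math. 168 (1992), 1--10.
\bibitem{BC} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000), 1--10.
\bibitem{CH1} D. Chakrabarti and P. S. Harrington, \emph{A modified Morrey--Kohn--H\"ormander identity and applications to the $\dbar$-problem}, arXiv:1811.03715.
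\bibitem{CH2} D. Chakrabarti and P. S. Harrington, \emph{Exact sequences and estimates for the $\dbar$-problem}, arXiv:2007.06405.
\bibitem{CLS} D. Chakrabarti, C. Laurent-Thi\'ebaut and M.-C. Shaw, \emph{On the $L^2$-Dolbeault cohomology of annuli}, arXiv:1602.03896.
\bibitem{CS1} D. Chakrabarti and M.-C. Shaw, \emph{$L^2$ Serre duality on domains in complex manifolds and applications}, Trans. Amer. Math. Soc. 364 (2012), 3529--3554; arXiv:1006.3117.
\bibitem{CS2} D. Chakrabarti and M.-C. Shaw, \emph{The $L^2$-cohomology of a bounded smooth Stein domain is not necessarily Hausdorff}, Math. Ann. 363 (2015), 1001--1021.
\bibitem{Du} A. Dufresnoy, \emph{Sur l'op\'erateur $d''$ et les fonctions diff\'erentiables au sens de Whitney}, Ann. Inst. Fourier 29 (1979), 229--238.
\bibitem{Eh} D. Ehsani, \emph{Exact regularity of $\dbar$ on pseudoconvex domains in $\cx^2$}, arXiv:1508.04915.
\bibitem{FLS} S. Fu, C. Laurent-Thi\'ebaut and M.-C. Shaw, \emph{Hearing pseudoconvexity in Lipschitz domains with holes via $\dbar$}, arXiv:1609.07454.
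\bibitem{Ha1} P. S. Harrington, \emph{The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries}, Math. Res. Lett. 15 (2008), 485--490.
\bibitem{Ha2} P. S. Harrington, \emph{Sobolev estimates for the Cauchy--Riemann complex on $C^1$ pseudoconvex domains}, Math. Z. 262 (2009), 199--217.
\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{Ko} J. J. Kohn, \emph{Global regularity for $\dbar$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. 181 (1973), 273--292.
\bibitem{LS} C. Laurent-Thi\'ebaut and M.-C. Shaw, \emph{On the Hausdorff property of some Dolbeault cohomology groups}, arXiv:1208.6417.
\bibitem{Mc} W. McLean, \emph{Strongly Elliptic Systems and Boundary Integral Equations}, Cambridge University Press, 2000.
\bibitem{MS} J. Michel and M.-C. Shaw, \emph{The $\dbar$ problem on domains with piecewise smooth boundaries with applications}, Trans. Amer. Math. Soc. 351 (1999), 4365--4380.
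\bibitem{Ry} V. S. Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. 60 (1999), 237--257.
\bibitem{Sh1} M.-C. Shaw, \emph{Global solvability and regularity for $\dbar$ on an annulus between two weakly pseudoconvex domains}, Trans. Amer. Math. Soc. 291 (1985), 255--267.
\bibitem{Sh2} M.-C. Shaw, \emph{The closed range property for $\dbar$ on domains with pseudoconcave boundary}, in Complex Analysis, Trends Math., Birkh\"auser, 2010, 307--320.
\bibitem{Sh3} M.-C. Shaw, \emph{$L^2$-Sobolev theory for $\dbar$ on domains in $\cx\mathbb{P}^n$}, arXiv:2507.19355.
\bibitem{SY} Z. Shi and L. Yao, \emph{A solution operator for the $\dbar$ equation in Sobolev spaces of negative index}, arXiv:2111.09245.
\bibitem{Ste} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
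\bibitem{Str} E. J. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\dbar$-Neumann Problem}, European Mathematical Society, 2010.
\bibitem{Ya} L. Yao, \emph{A universal $\dbar$ solution operator on nonsmooth strongly pseudoconvex domains}, arXiv:2412.20312.
\end{thebibliography}
\end{document}
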